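\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Id}{\operatorname{Id}}
\newenvironment{Proof}{\noindent{\bf\underline{Proof:} }}
{\hspace*{\fill}\rule{2.5mm}{2.5mm}\vskip1em}

\title{Complemented Subspaces of $L^p$ for $0<p\leq 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $L^p[0,1]$ is not prime for $0<p<1$, which answers a question
of Kalton. Up to isomorphism it has exactly two non-zero complemented
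subspaces. We also show that $L^1[0,1]$ has continuum many mutually
non-isomorphic complemented subspaces. This disproves the conjecture that
$\ell^1$ and $L^1$ are the only infinite-dimensional ones. All our
projections come from one idempotent kernel on the $ax+b$ group, which is
dominated by a function in the Wiener amalgam space $W(L^\infty,L^p)$
that vanishes outside a semigroup.
\end{abstract}

\noindent
{\bf AMS subject classification:} 46A16, 46B03, 46E30, 43A15

\noindent
{\bf Key Words:} complemented subspaces, prime spaces, quasi-Banach spaces,
Wiener amalgam spaces, Schur property

\section{Introduction}

A subspace of a quasi-Banach space is complemented if it is the range of a
bounded projection. The space is prime if it is isomorphic to each of its
infinite-dimensional complemented subspaces. The spaces $\ell^p$ are prime,
by Pe{\l}czy\'nski \cite{Pe} for $1\leq p<\infty$ and by Stiles \cite{St}
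for $0<p<1$. In contrast, $L^p=L^p[0,1]$ has uncountably many non-isomorphic
complemented subspaces if $1<p<\infty$ and $p\neq 2$ \cite{BRS}.

For $L^p$ with $p\leq 1$ there are two classical problems. Kalton \cite{Ka1}
described the operators on $L^p$, $0<p<1$, and proved that in any splitting
of this space into two summands one of them is isomorphic to $L^p$. He asked
whether $L^p$ is prime, see \cite{Ka2}. For $p=1$ it has been conjectured
that every infinite-dimensional complemented subspace is isomorphic to
$\ell^1$ or to $L^1$, see \cite{AK,AO}. This is true for subspaces with the
Radon--Nikod\'ym property (Lewis and Stegall \cite{LS}) and for subspaces
containing a copy of $L^1$ (Enflo and Starbird \cite{ES}). Spaces with
neither property are known among the $\mathcal{L}_1$-spaces \cite{JL} and
among the subspaces of $L^1$ \cite{BR}, but these constructions do not
provide projections on $L^1$. We know of no earlier solution of either
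problem.

Both problems have a negative answer. For $0<p<1$ we construct an
infinite-dimensional complemented subspace $Z_p$ of $L^p$ that is not
isomorphic to $L^p$ (Theorem \ref{thm_notprime}). Every non-zero complemented
subspace of $L^p$ is isomorphic to $L^p$ or to $Z_p$ (Theorem \ref{thm_two}).
In $L^1$ we find continuum many mutually non-isomorphic complemented subspaces
with the Schur property (Corollary \ref{cor_L1}), and another one that
contains $\ell^2$ but not $L^1$ (Theorem \ref{thm_hilbert}).

The method comes from Rauhut's convolution relations for quasi-Banach Wiener
amalgams \cite{Ra}. We would like to integrate a family of operators against
a reproducing kernel on the $ax+b$ group, but for $p<1$ such an integral need
not exist. As in \cite{Ra}, we control the kernel by its local suprema, pass
to a well-spread set and sum by the $p$-triangle inequality. We choose a
kernel that vanishes unless the translation parameter is strictly positive.
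Reading this parameter as time, we can attach any evolution family to the
kernel and still obtain a projection, and no entry of this projection needs
to be invertible.

That reproducing formulas give projections on sequence spaces is familiar
from \cite{FG,FJ}. Reproducing formulas with one-sided supports were used by
Rychkov \cite{Ry} to build extension operators. On Hilbert space, triangular
idempotents with zero diagonal go back to Larson \cite{La}.

Throughout, $0<p\leq 1$ and scalars are real. A $p$-Banach space is a
quasi-Banach space with $\|f+g\|^p\leq\|f\|^p+\|g\|^p$. We use freely that
$L^p(\mu)$ is isometric to $L^p$ for every non-zero, non-atomic,
$\sigma$-finite measure on a standard Borel space. An operator $S$
{\em factors through} $T$ if $S=ATB$ with bounded operators $A,B$. Thus $Y$
is isomorphic to a complemented subspace of the range of a projection $P$ if
and only if $\Id_Y$ factors through $P$. Constants denoted by $C$ may change
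from line to line.

\section{Basic properties}

Let $\G$ be a locally compact group with left Haar measure, and fix an open,
relatively compact neighborhood $Q$ of the identity. For a lower
semicontinuous function $\Phi\geq 0$ put
\[
\Phi^\sharp(x)\,:=\,\sup_{z\in xQ}\Phi(z),\qquad
\|\Phi|W(L^\infty,L^p)\|\,:=\,\|\Phi^\sharp|L^p(\G)\|.
\]
For such functions the supremum equals the essential supremum, so this is the
amalgam quasi-norm of \cite{Ra}. A countable family $(x_i)$ in $\G$ is
relatively separated if, for every compact set $K$, the sets $x_iK$ have
bounded overlap.

We need the following operator-valued version of the argument in
\cite[Theorem 5.1]{Ra}.

\begin{lemma}\label{lem_amalgam}
Let $(x_i)$ be relatively separated, and let $\Phi\in W(L^\infty,L^p)$ be
non-negative and lower semicontinuous. Then
\begin{equation}\label{columns}
\sup_j\sum_i\Phi(x_j^{-1}x_i)^p\,\leq\,C\,\|\Phi|W(L^\infty,L^p)\|^p.
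\end{equation}
Suppose that $E_i$ are $p$-Banach spaces and that $A_{ij}:E_j\to E_i$
satisfy $\|A_{ij}\|\leq\Phi(x_j^{-1}x_i)$. Then $(Af)_i=\sum_jA_{ij}f_j$
defines a bounded operator on the $\ell^p$-sum of the $E_i$, and
\begin{equation}\label{norm}
\|A\|^p\,\leq\,\sup_j\sum_i\|A_{ij}\|^p.
\end{equation}
\end{lemma}
\begin{Proof}
If $z\in x_j^{-1}x_iQ^{-1}$ then $\Phi(x_j^{-1}x_i)\leq\Phi^\sharp(z)$.
For fixed $j$ the sets $x_j^{-1}x_iQ^{-1}$ all have the measure of $Q^{-1}$,
and their overlap is bounded independently of $j$. Integrating $p$-th powers
over these sets gives (\ref{columns}). By the $p$-triangle inequality the
series defining $Af$ converge and
\[
\sum_i\Big\|\sum_jA_{ij}f_j\Big\|^p\,\leq\,
\sum_j\Big(\sum_i\|A_{ij}\|^p\Big)\|f_j\|^p .
\]
This is (\ref{norm}).
\end{Proof}

\section{An idempotent on the $ax+b$ group}

From now on $\G=\R\times(0,\infty)$, with the product
$(x,a)(y,b)=(x+ay,ab)$ and the left Haar measure $b^{-2}\,dy\,db$. Define
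\[
\Phi(y,b)\,:=\,
\begin{cases}
\min(b,b^{-1})^{1/2} & \mbox{if } y\in(0,3b)\cup(1,1+3b),\\
0 & \mbox{otherwise.}
\end{cases}
\]
This function is lower semicontinuous and vanishes outside the semigroup
$\{y>0\}$.

\begin{lemma}\label{lem_Phi}
$\Phi\in W(L^\infty,L^p)$ for every $p>0$.
\end{lemma}
\begin{Proof}
Take $Q=(-1,1)\times(1/2,2)$, so that $(y,b)Q=(y-b,y+b)\times(b/2,2b)$.
Then $\Phi^\sharp(y,b)\leq\sqrt2\,\min(b,b^{-1})^{1/2}$, and
$\Phi^\sharp(y,b)=0$ unless $y$ is within $7b$ of $0$ or $1$. Hence
\[
\|\Phi|W(L^\infty,L^p)\|^p\,\leq\,
28\cdot 2^{p/2}\int_0^\infty\min(b,b^{-1})^{p/2}\,\frac{db}{b},
\]
which is finite.
\end{Proof}

Let $\D$ be the set of dyadic intervals $I=[k2^{-n},(k+1)2^{-n})$ with
$k,n\in\Z$. We write $t_I$ for the left endpoint of $I$ and $\widehat I$ for
its dyadic parent, and we put $x_I:=(t_I,|I|)\in\G$. The sets
\[
x_I\big([0,1)\times[1,2)\big)\,=\,I\times[\,|I|,2|I|\,)
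\]
partition $\G$. Comparing Haar measures shows that $(x_I)_{I\in\D}$ is
relatively separated.

For a locally integrable function $f$ on $\R$ let $m_I(f)$ be its mean over
the {\em left neighbor} $[t_I-|I|,t_I)$ of $I$. Put
$c_I:=m_I-m_{\widehat I}$. The delayed averages
$D_nf:=\sum_{|I|=2^{-n}}m_I(f)\chi_I$ satisfy
\begin{equation}\label{telescope}
D_nf-D_{n-1}f\,=\,\sum_{|I|=2^{-n}}c_I(f)\chi_I .
\end{equation}
Our kernel is the matrix
\[
q_{IJ}\,:=\,\big(|I|/|J|\big)^{1/2}\,c_I(\chi_J),\qquad I,J\in\D.
\]

\begin{lemma}\label{lem_q}
The matrix $(q_{IJ})$ has the following properties.
\begin{itemize}\itemsep-1pt
\item[(a)] $|q_{IJ}|\leq\Phi(x_J^{-1}x_I)$. In particular, $q_{IJ}=0$ unless
$t_I>t_J$.
\item[(b)] $\sum_{K\in\D}q_{IK}q_{KJ}=q_{IJ}$, with absolute convergence.
\item[(c)] $q_{IJ}=1$ for $I=[1,2)$ and $J=[0,1)$.
\end{itemize}
\end{lemma}
\begin{Proof}
(a) We have $x_J^{-1}x_I=(y,b)$ with $y=(t_I-t_J)/|J|$ and $b=|I|/|J|$.
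The left neighbors of $I$ and of $\widehat I$ are contained in
$[t_I-3|I|,t_I)$. If the interior of this interval contains no endpoint of
$J$, then $\chi_J$ is constant there and $c_I(\chi_J)=0$. So $q_{IJ}\neq0$
forces $0<y<3b$ or $1<y<1+3b$. Both $m_I(\chi_J)$ and
$m_{\widehat I}(\chi_J)$ lie between $0$ and $\min(1,b^{-1})$. Therefore
$|q_{IJ}|\leq b^{1/2}\min(1,b^{-1})=\min(b,b^{-1})^{1/2}$.

(b) The series converges absolutely, because $|q_{IK}|\leq1$ and
$\sum_K|q_{KJ}|<\infty$ by (\ref{columns}). By (\ref{telescope}), its part
with $2^{-n}\leq|K|<2^n$ equals
\[
\big(|I|/|J|\big)^{1/2}\,c_I\big(D_n\chi_J-D_{-n}\chi_J\big).
\]
For large $n$ we have $D_n\chi_J=\chi_{J+2^{-n}}$ and
$\|D_{-n}\chi_J\|_\infty\leq2^{-n}|J|$. The functional $c_I$ is integration
against a bounded function of compact support, so the expression tends to
$q_{IJ}$.

(c) Here the left neighbors of $I$ and $\widehat I$ are $[0,1)$ and $[-2,0)$.
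\end{Proof}

\begin{remark}
An acyclic finite matrix is nilpotent, so it cannot be a non-zero idempotent.
Properties (a)--(c) are compatible because the times $t_I$ are densely
ordered: the column indexed by $J$ has non-zero entries at times decreasing
to $t_J$, and no earliest one.
\end{remark}

\section{Construction of projections}

Let $\DD$ denote the set of dyadic rationals.

\begin{definition}
An evolution family consists of $p$-Banach spaces $E_t$, $t\in\DD$, and
linear contractions $U(t,s):E_s\to E_t$, $s<t$, such that
$U(t,r)U(r,s)=U(t,s)$ whenever $s<r<t$.
\end{definition}

No continuity in $s$ or $t$ is required. Given such a family, let $X$ be the
$\ell^p$-sum of the spaces $E_{t_I}$, $I\in\D$, and put
\begin{equation}\label{def_P}
(Pf)_I\,:=\,\sum_{J:\,t_J<t_I}q_{IJ}\,U(t_I,t_J)f_J,\qquad f\in X.
\end{equation}
For $\E\subset\D$ we denote by $\pi_\E$ the corresponding coordinate
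projection on $X$.

\begin{Theorem}\label{thm_P}
For every evolution family the following statements hold.
\begin{itemize}\itemsep-1pt
\item[(a)] $P$ is a projection on $X$, and its norm is bounded by a constant
depending only on $p$.
\item[(b)] $U(1,0)$ factors through $P$.
\item[(c)] For each finite $\E\subset\D$ and each $\varepsilon>0$ there is a
finite $\E'\subset\D$ with $\|P\pi_\E-\pi_{\E'}P\pi_\E\|<\varepsilon$.
\end{itemize}
\end{Theorem}
\begin{Proof}
(a) The bound follows from Lemmas \ref{lem_amalgam}, \ref{lem_Phi} and
\ref{lem_q}(a). It suffices to check $P^2f=Pf$ when $f$ has a single non-zero
coordinate $f_J$. If $t_I\leq t_J$ then $(P^2f)_I=(Pf)_I=0$. Otherwise
\begin{align*}
(P^2f)_I\,&=\,\sum_{K:\,t_J<t_K<t_I}q_{IK}q_{KJ}\,U(t_I,t_K)U(t_K,t_J)f_J\\
&=\,\Big(\sum_{K\in\D}q_{IK}q_{KJ}\Big)U(t_I,t_J)f_J\,=\,(Pf)_I
\end{align*}
by Lemma \ref{lem_q}(a) and (b).

(b) By Lemma \ref{lem_q}(c), $U(1,0)$ is one of the entries of $P$.

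(c) By (\ref{norm}) the $p$-th power of the norm in question is at most
$\max_{J\in\E}\sum_{I\notin\E'}|q_{IJ}|^p$. This tends to zero as $\E'$
exhausts $\D$.
\end{Proof}

We call the operators $\pi_{\E'}P\pi_\E$ with finite $\E,\E'$ the finite
sections of $P$. If every $E_t$ is isometric to $L^p$ then so is $X$, and we
regard $PX$ as a complemented subspace of $L^p$.

\section{Complemented subspaces for $p<1$}

In this section $0<p<1$. The following lemma will distinguish our space from
$L^p$. It rests on the diagonal of an operator, a tool from \cite{Ka1}, and
we give a direct proof.

\begin{lemma}\label{lem_diag}
If $R_1,\dots,R_n$ are bounded operators on $L^p$ with
$R_1+\dots+R_n=\Id$, then $\|R_1\|+\dots+\|R_n\|\geq1$.
\end{lemma}
\begin{Proof}
In this proof all intervals are dyadic subintervals of $[0,1)$. Let $R$ be a
bounded operator on $L^p$, and fix representatives of the functions
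$R\chi_I$. For $x$ outside a single null set, $I\mapsto(R\chi_I)(x)$ is
additive. Hence the functions $h_m=\sum_{|I|=2^{-m}}|R\chi_I|^p$ increase with
$m$. Their integrals are at most $\|R\|^p$, so their limit $h$ is finite
almost everywhere. Passing to a common refinement gives
\[
\sum_{I\in\mathcal{I}}|(R\chi_I)(x)|^p\,\leq\,h(x)
\]
for every finite, and hence every countable, family $\mathcal{I}$ of
disjoint intervals.

Let $I_m(x)$ be the interval of length $2^{-m}$ containing $x$, and put
$d_m(x)=(R\chi_{I_m(x)})(x)$. The intervals $I_m(x)\setminus I_{m+1}(x)$ are
disjoint, so
\[
\sum_m|d_m(x)-d_{m+1}(x)|^p\,\leq\,h(x).
\]
Thus $d_m$ converges almost everywhere to a function $d_R$. For each
interval $J$, Fatou's lemma gives
\[
\int_J|d_R|^p\,\leq\,\liminf_{m\to\infty}
\sum_{I\subset J,\ |I|=2^{-m}}\|R\chi_I\|^p\,\leq\,\|R\|^p|J|.
\]
It follows that $|d_R|\leq\|R\|$ almost everywhere. Since $d_R$ is linear in
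$R$ and $d_{\Id}=1$, we obtain $1=\sum_kd_{R_k}\leq\sum_k\|R_k\|$.
\end{Proof}

For $t\in\DD$ let $\Omega_t=[0,1)^{\DD\cap(-\infty,t]}$, with the product of
Lebesgue measures and with coordinates $\omega_r$, $r\leq t$. Put
$E_t=L^p(\Omega_t)$. For $s<t$ let $U(t,s)$ be the isometry that regards a
function of $(\omega_r)_{r\leq s}$ as a function of $(\omega_r)_{r\leq t}$.
This is an evolution family. We denote the range of its projection $P$ by
$Z_p$.

\begin{Theorem}\label{thm_notprime}
$Z_p$ is an infinite-dimensional complemented subspace of $L^p$, and no
complemented subspace of $Z_p$ is isomorphic to $L^p$. In particular, $L^p$
is not prime.
\end{Theorem}
\begin{Proof}
By Theorem \ref{thm_P}, $Z_p$ is non-zero and complemented. As a quotient of
$L^p$ it has no non-zero continuous linear functional, so it is
infinite-dimensional.

Fix $n\in\N$. For $1\leq k\leq n$ define $M_k$ on $X$ by
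\[
(M_kf)_I(\omega)\,:=\,\chi_{[(k-1)/n,\,k/n)}(\omega_{t_I})\,f_I(\omega).
\]
Let $f\in Z_p$. Then $f=Pf$, and only times $t_J<t_I$ occur in (\ref{def_P}).
So $f_I$ does not depend on the variable $\omega_{t_I}$, and Fubini's theorem
gives $\|M_kf\|^p=\|f\|^p/n$. The operators $R_k:=PM_k|_{Z_p}$ on $Z_p$
therefore satisfy
\begin{equation}\label{split}
R_1+\dots+R_n\,=\,\Id_{Z_p},\qquad \|R_k\|\,\leq\,\|P\|\,n^{-1/p}.
\end{equation}
Suppose that $\Id_{L^p}=AB$ with $B:L^p\to Z_p$ and $A:Z_p\to L^p$. Applying
Lemma \ref{lem_diag} to the operators $AR_kB$ yields
\[
1\,\leq\,\|A\|\,\|B\|\,\|P\|\,n^{1-1/p}.
\]
This is false for large $n$.
\end{Proof}

We now show that there are no further examples. That there is room for at
most one isomorphism class besides $L^p$ is an observation of Kalton, see
\cite{Ka2}. We include a proof, which uses three known results. Let
$V:L^p\to L^p([0,1]^2)$ be given by $Vf(x,y)=f(x)$.

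\begin{itemize}
\item[(K)] (Kalton \cite[Section 3]{Ka1}.) Every bounded operator $T$ on $L^p$
has the form $Tf=\sum_{n\geq1}a_n\cdot(f\circ\sigma_n)$ almost everywhere.
Here the $a_n$ are Borel functions, the $\sigma_n:[0,1]\to[0,1]$ are Borel
maps with $\sigma_n(s)\neq\sigma_m(s)$ for $n\neq m$, and
\[
\sum_n\int_{\sigma_n^{-1}(F)}|a_n|^p\,\leq\,\|T\|^p|F|
\quad\mbox{for all Borel sets }F.
\]
\item[(R)] (Rokhlin \cite{Rok}.) Let $\nu\neq0$ be a finite measure on a
standard Borel space, and let $\sigma$ be a Borel map into $[0,1]$ whose image
measure $\mu$ is non-atomic. Suppose that $\sigma$ is injective on no set of
positive measure. Then $\nu$ is isomorphic modulo null sets to
$\mu\otimes dy$ on $[0,1]^2$, with $\sigma$ corresponding to the first
coordinate. Consequently, the map $f\mapsto f\circ\sigma$ from $L^p(\mu)$ to
$L^p(\nu)$ equals $V$ up to surjective isometries on both sides.
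\item[(P)] (Pe{\l}czy\'nski's decomposition method \cite{Pe}, which needs no
convexity.) If each of two $p$-Banach spaces $Y,Y'$ is isomorphic to a
complemented subspace of the other, and $Y'\cong\ell^p(Y')$, then $Y\cong Y'$.
\end{itemize}

\begin{lemma}\label{lem_dichotomy}
Let $T\neq0$ be a bounded operator on $L^p$ through which $\Id_{L^p}$ does not
factor. Then $T$ factors through $V$, and $V$ is a norm limit of operators
that factor through $T$.
\end{lemma}
\begin{Proof}
Represent $T$ as in (K). On $\{(n,s):a_n(s)\neq0\}$ consider the measure
$d\nu=|a_n(s)|^p\,ds$ and the map $\sigma(n,s)=\sigma_n(s)$. The image measure
$\mu$ is at most $\|T\|^p$ times Lebesgue measure. We distinguish two cases.

In the first case $\sigma$ is injective on some set of positive measure.
After renumbering, $\sigma_1$ is then injective on a Borel set
$G\subset\{a_1\neq0\}$ of positive measure.

In the second case there is no such set. We renumber so that
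$G:=\{a_1\neq0\}$ has positive measure. The operator $T$ is the product of the
natural map $L^p\to L^p(\mu)$, of composition with $\sigma$, and of the
contraction $g\mapsto\sum_na_n\,g(n,\cdot)$ from $L^p(\nu)$ to $L^p$. So $T$
factors through $V$ by (R).

In both cases we now isolate the first term of $T$. Let $0<\varepsilon<1$. For
a dyadic interval $I\subset[0,1)$ put $G_I=G\cap\sigma_1^{-1}(I)$, and define
measures on $I$ by
\[
\mu_I(F)=\int_{G_I\cap\sigma_1^{-1}(F)}|a_1|^p,\qquad
\eta_I(F)=\sum_{n\geq2}\int_{G_I\cap\sigma_n^{-1}(F)}|a_n|^p .
\]
Both have bounded densities. We have
$\sum_{|I|=2^{-m}}\mu_I(I)=\int_G|a_1|^p>0$, whereas
\[
\sum_{|I|=2^{-m}}\eta_I(I)\,\leq\,
\sum_{n\geq2}\int_{\{|\sigma_n-\sigma_1|\leq2^{-m}\}}|a_n|^p\,\longrightarrow\,0
\]
by dominated convergence. Hence $\eta_I(I)<\varepsilon^p\mu_I(I)$ for some
$I$. This interval contains a Borel set $F$ of positive measure on which
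$\eta_I\leq\varepsilon^p\mu_I$ and on which the density of $\mu_I$ is bounded
away from zero.

Let $B:L^p(F,\mu_I)\to L^p$ be extension by zero. Put
$G'=G\cap\sigma_1^{-1}(F)$, and define $A:L^p\to L^p(G',|a_1|^p\,ds)$ by
$Ag=(g/a_1)|_{G'}$. Both operators are bounded. The map $Sf=f\circ\sigma_1$
is an isometry from $L^p(F,\mu_I)$ into $L^p(G',|a_1|^p\,ds)$, and
\[
\|ATBf-Sf\|^p\,\leq\,\int_F|f|^p\,d\eta_I\,\leq\,\varepsilon^p\|f\|^p .
\]
In the first case $S$ is surjective, since an injective Borel map has a Borel
inverse on its range. Then $ATB$ is invertible by the Neumann series, so
$\Id_{L^p}$ factors through $T$, contrary to our assumption. We are therefore
in the second case, where (R) identifies $S$ with $V$. Since $\varepsilon$ was
arbitrary, the lemma follows.
\end{Proof}

\begin{Theorem}\label{thm_two}
Every non-zero complemented subspace of $L^p$, $0<p<1$, is isomorphic to
exactly one of the spaces $L^p$ and $Z_p$. The space $Z_p$ is prime.
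\end{Theorem}
\begin{Proof}
A complemented subspace of $L^p$ that contains a complemented copy of $L^p$
is isomorphic to $L^p$ by (P). Call the remaining non-zero complemented
subspaces small.

Let $Y_1,Y_2$ be small, with projections $T_1,T_2$. Lemma \ref{lem_dichotomy},
applied to both projections, shows that $T_1$ is a norm limit of operators
$AT_2B$. For a sufficiently good approximation, $T_1AT_2B|_{Y_1}$ is
invertible on $Y_1$. Hence $Y_1$ is isomorphic to a complemented subspace of
$Y_2$.

The space $Y'=\ell^p(Z_p)$ is complemented in $\ell^p(L^p)\cong L^p$. Letting
the operators in (\ref{split}) act on each coordinate, we see as before that
$Y'$ is small. Since $Y'\cong\ell^p(Y')$, every small space is isomorphic to
$Y'$ by (P). By Theorem \ref{thm_notprime} this applies to $Z_p$ and to all
its non-zero complemented subspaces.
\end{Proof}

\section{Examples on the Cantor group}

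For $p=1$ the estimate (\ref{split}) gives no contradiction, and we use
convolution semigroups instead. We draw on two classical examples: Cost\'e's
singular convolution operators that map weakly compact sets to compact sets
(see \cite[Chapter III]{DU}), and Rosenthal's convolution by a biased coin
\cite{Ro2}.

Let $\Omega$ be a countably infinite product of copies of $\{-1,1\}$ with its
Haar measure. Assign a rate $\rho_n>0$ to the $n$-th coordinate. For $t>0$
let $T_t$ be convolution with the distribution of independent signs
$\epsilon_n$ with means $e^{-t\rho_n}$. It is a contraction on $L^1(\Omega)$,
and it acts on the Walsh functions $w_F=\prod_{n\in F}\omega_n$ by
\begin{equation}\label{walsh}
T_tw_F\,=\,\exp\Big(-t\sum_{n\in F}\rho_n\Big)\,w_F .
\end{equation}
So $E_t=L^1(\Omega)$ and $U(t,s)=T_{t-s}$ form an evolution family.
Theorem \ref{thm_P} provides a projection on $X=L^1(\D\times\Omega)$ through
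which $T_1$ factors.

Starting from $r_1=1$, choose integers recursively such that
\begin{equation}\label{growth}
N_k\,\geq\,k\,e^{2r_k}\,2^{N_1+\dots+N_{k-1}},\qquad r_{k+1}\,=\,kN_k .
\end{equation}
For an infinite set $\alpha\subset\N$ let
$\Omega_\alpha=\prod_{k\in\alpha}\{-1,1\}^{N_k}$, and give the rate $r_k$ to
all coordinates in the block with index $k$. We write $T^\alpha_t$,
$X_\alpha$ and $P_\alpha$ for the resulting objects, and we put
$Y_\alpha=P_\alpha X_\alpha$. Recall that a Banach space has the Schur
property if its weakly null sequences converge in norm.

\begin{lemma}\label{lem_schur}
$Y_\alpha$ has the Schur property.
\end{lemma}
\begin{Proof}
Let $(f_n)$ be weakly null in $Y_\alpha$, and let $\varepsilon>0$. By the
Dunford--Pettis criterion there are a finite $\E\subset\D$ and $M<\infty$
such that every $f_n$ is within $\varepsilon$ of the set
\[
K\,=\,\{f\in X_\alpha:\ f=\pi_\E f,\ |f|\leq M\}.
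\]
Since $r_k\to\infty$, (\ref{walsh}) shows that $T_t^\alpha$ is compact on
$L^2(\Omega_\alpha)$ for every $t>0$. So each finite section of $P_\alpha$
maps $K$ to a totally bounded subset of $X_\alpha$. By Theorem \ref{thm_P}(c),
$P_\alpha K$ is totally bounded as well. Each $f_n=P_\alpha f_n$ is within
$\|P_\alpha\|\varepsilon$ of $P_\alpha K$. Thus $(f_n)$ is totally bounded,
and being weakly null it tends to zero in norm.
\end{Proof}

\begin{Theorem}\label{thm_distinct}
Let $\alpha,\beta\subset\N$ be infinite.
\begin{itemize}\itemsep-1pt
\item[(a)] If $\alpha\setminus\beta$ is infinite, then $Y_\alpha$ is not
isomorphic to a complemented subspace of $Y_\beta$.
\item[(b)] $Y_\alpha$ is not isomorphic to a complemented subspace of $\ell^1$.
\end{itemize}
\end{Theorem}
\begin{Proof}
The operator $T=T_1^\alpha$ factors through $P_\alpha$. So it suffices to show
that it factors neither through $P_\beta$ nor through $\Id_{\ell^1}$.

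We first define functionals that detect $T$. Let $k\in\alpha$, and write
$\omega^{(k)}$ for the block of $\omega\in\Omega_\alpha$ with index $k$. For
$\xi\in\{-1,1\}^{N_k}$ let $\chi_\xi$ be the characteristic function of
$\{\omega:\omega^{(k)}=\xi\}$, and put
\[
H_\xi\,=\,\big\{\omega:\ \langle\xi,\omega^{(k)}\rangle>\tfrac12N_ke^{-r_k}\big\}.
\]
For an operator $S$ on $L^1(\Omega_\alpha)$ set
$\Lambda_k(S)=\sum_\xi\int_{H_\xi}S\chi_\xi$. Then
\begin{equation}\label{L1}
|\Lambda_k(S)|\,\leq\,\sum_\xi\|S\chi_\xi\|_1 .
\end{equation}
Put $\delta_k=4e^{2r_k}/N_k$, which tends to zero. The number $\Lambda_k(T)$
is the probability that the average of $N_k$ independent signs with mean
$e^{-r_k}$ exceeds $\frac12e^{-r_k}$. Chebyshev's inequality gives
\begin{equation}\label{L2}
\Lambda_k(T)\,\geq\,1-\delta_k .
\end{equation}
The same inequality for unbiased signs shows that each $\omega$ lies in at
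most $\delta_k2^{N_k}$ of the sets $H_\xi$. For an operator
$Sf=(\int fv)\,u$ of rank one it follows that
\begin{equation}\label{L3}
|\Lambda_k(S)|\,\leq\,2^{-N_k}\|v\|_\infty\sum_\xi\int_{H_\xi}|u|
\,\leq\,\delta_k\|S\| .
\end{equation}

(a) Suppose that $T=AP_\beta B$. Let $\mathcal{P}_m$ be the partition of
$\Omega_\alpha$ determined by its first $m$ blocks. The functions
$\sum_{F\in\mathcal{P}_m}|B\chi_F|$ increase to a function $h\in X_\beta$
with $\|h\|_1\leq\|B\|$. For every $k\in\alpha$ we have
\begin{equation}\label{dominate}
\sum_\xi|B\chi_\xi|\,\leq\,h .
\end{equation}
Choose a finite $\E\subset\D$ and $M<\infty$ such that
$G=(\E\times\Omega_\beta)\cap\{h\leq M\}$ satisfies
$\|A\|\,\|P_\beta\|\int_{G^c}h\leq1/4$. Then choose a finite section $P'$ with
$\|A\|\,\|P_\beta\pi_\E-P'\|\,\|B\|\leq1/4$, and put $S=AP'\chi_GB$. We have
\[
T-S\,=\,AP_\beta\chi_{G^c}B+A(P_\beta\pi_\E-P')\chi_GB .
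\]
By (\ref{L1}) and (\ref{dominate}) this gives $|\Lambda_k(T-S)|\leq1/2$. Hence
\begin{equation}\label{lower}
\Lambda_k(S)\,\geq\,\tfrac12-\delta_k\qquad\mbox{for all }k\in\alpha.
\end{equation}

On the other hand, $S$ is a finite sum of operators $A'T_s^\beta B'$ with
$s>0$. Here $A'$ and $B'$ are bounded operators between the respective
$L^1$-spaces, and $|B'\chi_\xi|\leq M$ for all $k$ and $\xi$. Let
$k\in\alpha\setminus\beta$. Write $T_s^\beta=T'+T''$, where $T'$ is the part
of (\ref{walsh}) belonging to the Walsh functions that involve only blocks
with index less than $k$. Then $T'$ is a sum of at most
$2^{N_1+\dots+N_{k-1}}$ contractions of rank one on $L^1(\Omega_\beta)$.
Since $k\notin\beta$, the operator $T''$ has norm at most $e^{-sr_{k+1}}$ on
$L^2(\Omega_\beta)$. Using (\ref{L3}) for $T'$, (\ref{L1}) for $T''$, and then
(\ref{growth}), we get
\begin{align*}
|\Lambda_k(A'T_s^\beta B')|
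\,&\leq\,\|A'\|\Big(\|B'\|\,2^{N_1+\dots+N_{k-1}}\delta_k
+M\,2^{N_k}e^{-sr_{k+1}}\Big)\\
&\leq\,\|A'\|\Big(4\|B'\|/k+M\big(2e^{-sk}\big)^{N_k}\Big).
\end{align*}
So $\Lambda_k(S)\to0$ as $k\to\infty$ in $\alpha\setminus\beta$. This
contradicts (\ref{lower}).

(b) Suppose that $T=AB$, where $B$ maps into $\ell^1$. Define $h\in\ell^1$ as
in (a), and choose a finite set $G\subset\N$ with
$\|A\|\sum_{n\notin G}h(n)\leq1/2$. Then $S=A\chi_GB$ satisfies (\ref{lower}).
But $S$ has finite rank, so $\Lambda_k(S)\to0$ by (\ref{L3}).
\end{Proof}

\begin{corollary}\label{cor_L1}
$L^1$ has continuum many mutually non-isomorphic, infinite-dimensional
complemented subspaces with the Schur property. None of them is isomorphic to
$\ell^1$ or to $L^1$.
\end{corollary}
\begin{Proof}
Let $\alpha$ run through a family of continuum many infinite subsets of $\N$
with pairwise finite intersections. Apply Lemma \ref{lem_schur} and
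Theorem \ref{thm_distinct}, and recall that $L^1$ fails the Schur property.
\end{Proof}

\begin{remark}
By the theorem of Lewis and Stegall \cite{LS}, the spaces $Y_\alpha$ fail the
Radon--Nikod\'ym property. Moreover, a Banach lattice that is isomorphic to a
complemented subspace of $L^1$ is isomorphic to some $L^1(\mu)$, see
\cite{AW,HMST}. So $Y_\alpha$ is a complemented subspace of a separable
Banach lattice that is not isomorphic to any Banach lattice. A non-separable
example of this kind was given in \cite{HMST}.
\end{remark}

Constant rates lead to a space of a different kind. The next statement is
modelled on Rosenthal's results for a single convolution operator \cite{Ro2}.
We use two known facts.
\begin{itemize}
\item[(B)] (Bonami \cite{Bo}.) If all rates equal $1$, then for $r>1$ and
$t\geq s>0$ the operator $T_t$ is a contraction from $L^r(\Omega)$ to
$L^u(\Omega)$, where $u=1+e^{2s}(r-1)$.
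\item[(M)] (Rosenthal and Maurey, see \cite{Ro1} and \cite[Chapter 7]{AK}.)
A reflexive subspace $Y$ of $L^1(\mu)$, with $\mu$ $\sigma$-finite, has
Rademacher type greater than $1$. If it has type $r'$ and $1<r<r'$, then there
is a probability density $\varphi>0$ with
$\int|f|^r\varphi^{1-r}\,d\mu\leq C\|f\|_1^r$ for all $f\in Y$.
\end{itemize}

\begin{Theorem}\label{thm_hilbert}
Let all rates equal $1$. Then the complemented subspace $PX$ of $L^1$ contains
a copy of $\ell^2$, and each of its reflexive subspaces is isomorphic to a
Hilbert space. In particular, it contains no copy of $L^1$.
\end{Theorem}
\begin{Proof}
The coordinate functions span a copy of $\ell^2$ in $L^1(\Omega)$, on which
$T_1=e^{-1}\Id$. Since $T_1$ factors through $P$, the space $PX$ contains
$\ell^2$.

Let $Y\neq\{0\}$ be a reflexive subspace of $PX$, and let $r_*\in(1,2]$ be the
supremum of its types. Its unit ball is weakly compact. By the
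Dunford--Pettis criterion and Theorem \ref{thm_P}(c) there is a finite section
$P'$ with $\|f-P'f\|_1\leq\frac14\|f\|_1$ on $Y$. Let $s>0$ be the smallest
difference $t_I-t_J$ among the non-zero entries of $P'$. Choose $1<r<r_*$ such
that $u=1+e^{2s}(r-1)>r_*$, and take $\varphi$ as in (M). For
$G=\{\varphi\leq M\}$ and $f\in Y$ we have
\[
\|\chi_Gf\|_r\leq CM^{1-1/r}\|f\|_1,\qquad
\|\chi_{G^c}f\|_1\leq C\Big(\int_{G^c}\varphi\Big)^{1-1/r}\|f\|_1,
\]
the second by H\"older's inequality. So for large $M$ the operator
$Sf=P'(\chi_Gf)$ satisfies $\|Sf\|_1\geq\frac12\|f\|_1$ on $Y$. By (B) it also
satisfies $\|Sf\|_u\leq C\|f\|_1$. All functions $Sf$ vanish outside a fixed
set of finite measure. Hence $S$ embeds $Y$ isomorphically into
$L^{\min(u,2)}$. If $u<2$, then $Y$ has type $u>r_*$, which is impossible.
Therefore $Y$ embeds into $L^2$.

The last assertion follows because $L^1$ contains a copy of $\ell^{3/2}$,
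see \cite{AK}.
\end{Proof}

\end{document}
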